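\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\back}{\backslash}
\newcommand{\ph}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Remarks on complex hyperbolic cusps and $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

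\keywords{Complex hyperbolic Kleinian groups, cusps, knot groups, pluriharmonic functions}
\subjclass[2020]{Primary: 22E40, 57K32; Secondary: 32Q05, 58J50}

\begin{abstract}
Let $\Gamma$ be a discrete subgroup of $\PU(n,1)$, $n\ge2$. A cusp of $\Gamma$ with stabilizer $P$
contributes the space $H_{2n-2}(P,\Q)$ to the homology of $\Gamma$. For a lattice, there can be linear
relations among these classes. We prove that there are none if the critical exponent of $\Gamma$ is less
than $2n$, and that this condition holds whenever $\Gamma$ is of type $\FP_n$ and is not a lattice.
The case $n=2$ has the following consequence: No non-uniform lattice in $\PSL_2(\C)$, and no group of
a non-trivial knot, is isomorphic to a discrete subgroup of $\PU(2,1)$. Geometric finiteness is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

This note concerns the groups of $3$-manifolds which can act properly on the complex hyperbolic plane.
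Let $Y$ be a compact, connected, orientable $3$-manifold whose boundary is a non-empty union of tori.
When the interior of $Y$ is hyperbolic, the inclusion $\SO_0(3,1)\subset\PU(3,1)$ makes $\pi_1(Y)$ a discrete
subgroup of $\PU(3,1)$. The problem is to decide whether one dimension less can suffice, that is, whether a representation
\begin{equation}\label{rho}
\rho:\pi_1(Y)\longrightarrow \PU(2,1)
\end{equation}
can be both discrete and faithful.

Take, for instance, the exterior of the figure eight knot. None of the obvious tests excludes its group.
The cohomological dimension is $2$, and the only non-cyclic nilpotent subgroups are peripheral copies of $\Z^2$,
which fit into the Heisenberg group. Moreover, the group does have non-elementary representations (\ref{rho}) with discrete image.
The difficulty is that nothing forces such an image to be geometrically finite, and there is no tameness theorem
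to describe the ends of the quotient.

Representations (\ref{rho}) have mostly been studied in connection with spherical CR structures. Schwartz \cite{Sch} found the Whitehead link
complement as the manifold at infinity of a discrete subgroup of $\PU(2,1)$. For the figure eight knot, Falbel \cite{Fa} gave a
representation into a Picard modular group, and Deraux and Falbel \cite{DF} obtained a uniformization from a different representation.
In both uniformizations the holonomy has a kernel. Many further boundary unipotent representations are computed in \cite{FKR}.
As far as we are aware, it was not known whether a discrete representation of a cusped hyperbolic $3$-manifold group can ever be faithful.
For a survey of discrete subgroups of $\PU(n,1)$ and of the open questions about them, see \cite{Ka}.

Our main result answers this for all $Y$ which are irreducible.

\begin{theo}\label{theo1}
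Let $Y$ be as above and irreducible. Then $\pi_1(Y)$ is isomorphic to a discrete subgroup of $\PU(2,1)$ if and only if
$Y$ is a solid torus, the product $T^2\times[0,1]$, or the twisted interval bundle over the Klein bottle.
In particular, no non-uniform lattice in $\PSL_2(\C)$, and no group of a non-trivial knot, has a discrete and faithful
representation into $\PU(2,1)$.
\end{theo}

The feature of $Y$ that is used is the relation
\begin{equation}\label{tori}
[T_1]+\dots+[T_r]=0\ \in\ H_2(Y,\Q)
\end{equation}
among its boundary tori. We show, in every dimension, that relations of this kind can occur only for groups of the largest possible growth.
Normalize complex hyperbolic $n$-space $X$ so that its sectional curvatures lie in $[-4,-1]$. The critical exponent $\delta(\Gamma)$ of a
discrete group $\Gamma$ is the abscissa of convergence of $\sum_{\gamma} e^{-s\,d(x,\gamma x)}$, and $\delta(\Gamma)\le 2n$.
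A cusp of $\Gamma$ is a point of $\partial X$ fixed by a parabolic element of $\Gamma$.

\begin{theo}\label{theo2}
Let $\Gamma$ be a discrete subgroup of $\PU(n,1)$, $n\ge2$, with $\delta(\Gamma)<2n$. Then the natural map
\begin{equation}\label{cusp-map}
\bigoplus_{P} H_{2n-2}(P,\Q)\longrightarrow H_{2n-2}(\Gamma,\Q)
\end{equation}
is injective. Here $P$ runs over the stabilizers of a set of representatives for the $\Gamma$-orbits of cusps.
\end{theo}

The growth condition, in turn, follows from an algebraic one.\footnote{A group $\Gamma$ is of type $\FP_n(\Q)$ if the trivial module $\Q$
has a resolution by free $\Q\Gamma$-modules which are finitely generated in degrees $\le n$. Finitely presented groups are of type $\FP_2(\Q)$.}

\begin{theo}\label{theo3}
Let $\Gamma$ be a discrete subgroup of $\PU(n,1)$, $n\ge2$, of type $\FP_n(\Q)$. If $\Gamma$ is not a lattice, then $\delta(\Gamma)<2n$.
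\end{theo}

The proof of Theorem~\ref{theo2} runs as follows. A relation is the boundary of a hypersurface in $\Gamma\back X$, and this hypersurface can be
continued into the cusps. On a cyclic cover it gives a step function $g$ of finite energy, equal to $0$ on one side of a cusp and to $1$ on the other.
Both sides have infinite volume. Since $\delta(\Gamma)<2n$, the Laplacian has a spectral gap, so that $g$ differs from a harmonic function $h$
by a square integrable function. The K\"ahler condition makes $h$ pluriharmonic. But the constant term of a pluriharmonic function along the cusp is a
polynomial, and a polynomial cannot imitate a step.

\begin{rem}
(i) The use of harmonic functions of finite energy to study the ends of complete K\"ahler manifolds is due to Gromov \cite{Gr} and Li \cite{Li}, and was
developed by Napier and Ramachandran \cite{NR}. Those results concern ends cut off by compact hypersurfaces. Our hypersurfaces are not compact and
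need not separate, and our manifolds do not have bounded geometry.

(ii) The principle behind Theorem~\ref{theo3}, that a region with small boundary must carry a large amount of homology, is due to Bowen \cite{Bo}.
He bounds the Cheeger constant from below, uniformly, under a hypothesis on the asymptotic Betti numbers of all finitely generated subgroups.
Our hypothesis involves only $\Gamma$ itself, and we claim no uniform bound.

(iii) The argument needs a cusp. We make no assertion about closed $3$-manifolds.
\end{rem}

The paper is arranged as follows. Section~\ref{sec2} describes the cusps which contribute to (\ref{cusp-map}) and reduces Theorem~\ref{theo2} to the
case of unipotent stabilizers. Section~\ref{sec3} gives examples showing that the hypotheses are needed. In Section~\ref{sec4}, a relation is converted
into a circle valued map of finite energy. In Section~\ref{sec5}, we pass to a cover and deduce Theorem~\ref{theo2} from an analytic statement,
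Proposition~\ref{prop-step}, which is proved in Section~\ref{sec6}. Section~\ref{sec7} contains the proof of Theorem~\ref{theo3}.
Finally, in Section~\ref{sec8}, we prove Theorem~\ref{theo1} and give applications to the number of cusps, to non-faithful representations,
and to pseudo-Anosov mapping classes.

\section{Cusps of large rank}\label{sec2}

In this section, we fix coordinates at a cusp and collect some standard facts. We assume throughout that $n\ge2$.

\subsection{Coordinates}
We use the Siegel domain
$$X=\{\,(z,w)\in\C^{n-1}\times\C\mid \Im w>|z|^2\,\},$$
and define $t:X\to\R$ by $e^{2t}=\Im w-|z|^2$. This is a Busemann function at $\infty$, with $|dt|=1$. The Heisenberg group $N$ consists of the maps
\begin{equation}\label{heis}
(z,w)\longmapsto \big(\,z+a,\ w+2i\,\textstyle\sum_j z_j\bar a_j+i|a|^2+b\,\big),\qquad a\in\C^{n-1},\ b\in\R.
\end{equation}
It acts simply transitively on each level set of $t$, so that $X\simeq N\times\R$. The group $\UU(n-1)$ acts on the variable $z$, and the dilation
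$(z,w)\mapsto(e^{\tau}z,e^{2\tau}w)$ is an isometry which adds $\tau$ to $t$. For a suitable Haar measure $d\nu$ on $N$,
\begin{equation}\label{volume}
d\!\vol=e^{-2nt}\,d\nu\,dt.
\end{equation}

A continuous homomorphism $y:N\to\R$ is a real linear function of $a$. We also write $y$ for the same linear function of $z$, viewed as a function on $X$.
The form $dy$ is invariant under $N$ and is multiplied by $e^\tau$ under the dilation. Hence
\begin{equation}\label{dy}
|dy|=\text{const}\cdot e^{t}.
\end{equation}

If $\Gamma$ is discrete and torsion free, let $\lambda_0(\Gamma)$ be the bottom of the $L^2$-spectrum of the Laplacian on $\Gamma\back X$.
By \cite{Co}, see also \cite{Le}, it is equal to $n^2$ if $\delta(\Gamma)\le n$ and to $\delta(\Gamma)(2n-\delta(\Gamma))$ otherwise. Thus
\begin{equation}\label{corlette}
\delta(\Gamma)<2n\iff\lambda_0(\Gamma)>0.
\end{equation}
Note that $\delta$ does not increase on passing to a subgroup, and is unchanged if the index is finite.

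\subsection{Stabilizers}
Given a cusp of a discrete group $\Gamma$, we choose coordinates in which it is the point $\infty$. Its stabilizer $P$ is then a discrete subgroup of $N\rtimes\UU(n-1)$
and acts on $N$. We use the following theorem of Auslander \cite{Au}, in the form given in \cite{Ap}, Theorem~3.1.

\begin{prop}\label{auslander}
After conjugating $P$ by an element of $N$, there is a connected Lie subgroup $A\subset N$ which is preserved by $P$, with compact quotient.
A subgroup $P^*$ of finite index in $P$ acts freely on $A$ by left translations.
\end{prop}

The rank of the cusp is $\dim A$. The group $P$ is finitely generated, and $H_j(P,\Q)=0$ for $j>\dim A$. So only cusps of rank $2n-2$ or $2n-1$
contribute to (\ref{cusp-map}). We call these cusps \emph{large}, and we call a cusp \emph{unipotent} if $P\subset N$.

\begin{lem}\label{lem-large}
For a large cusp, either $A=N$ or $A=\ker y$ for a non-zero homomorphism $y$. The group $P\cap N$ has finite index in $P$ and is a cocompact lattice in $A$.
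\end{lem}

\begin{proof}
A subalgebra of codimension one in a nilpotent Lie algebra is an ideal. This gives the first assertion. In particular, $A$ is normal in $N$, and the conjugation in
Proposition~\ref{auslander} does not affect the second. An element of $P^*$ acts by $x\mapsto \nu\cdot u(x)$, with $\nu\in N$ and $u\in\UU(n-1)$.
As this is a left translation on $A$, the automorphism $u$ is trivial on $A$. The image of $A$ in $\C^{n-1}$ contains a real hyperplane and so spans
$\C^{n-1}$ over $\C$. Therefore $u=1$ and $P^*\subset P\cap N\subset A$.
\end{proof}

For a cusp of small rank, there need not be a horoball whose quotient by $P$ embeds in $\Gamma\back X$. This problem does not arise for large cusps.

\begin{lem}\label{lem-horoball}
Suppose that $\Gamma$ is torsion free, and let $P_1,\dots,P_r$ be the stabilizers of inequivalent large unipotent cusps. There are closed horoballs $B_i$ at
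these cusps such that the quotients $C_i=P_i\back B_i$ embed in $\Gamma\back X$ as disjoint closed subsets.
\end{lem}

\begin{proof}
Let $\mu$ be a Margulis constant for $X$, and consider one of the cusps, with coordinates as above. The group $A$ is normalized by $N$ and by the dilations,
and these act transitively on $X$. Hence the volume of an intrinsic ball of radius $\mu/2$ in an orbit $A\cdot x$ does not depend on $x$. On the other hand,
conjugation by $N$ preserves the Haar measure of $A$, so that the volume of $P\back A\cdot x$ is a constant multiple of $e^{-(\dim A+1)t(x)}$.
Thus, when $t(x)$ is large, the ball does not embed in the quotient, and some $\gamma\ne1$ in $P$ moves $x$ by less than $\mu$.

Choose a horoball with this property at each of the $r$ cusps. By the Margulis lemma, \cite{BGS}, two parabolic elements of $\Gamma$ which move a common point by less than $\mu$
have the same fixed point. So two $\Gamma$-translates of our horoballs are equal or disjoint. After shrinking each horoball by $1$, distinct translates are at distance at least $2$,
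and their union is closed.
\end{proof}

\subsection{A reduction}
By a \emph{relation} for $\Gamma$ we mean a non-zero element of the kernel of (\ref{cusp-map}).

\begin{lem}\label{lem-reduction}
If $\Gamma$ has a relation, then some torsion free subgroup of $\Gamma$ has a relation involving only large unipotent cusps.
\end{lem}

\begin{proof}
Let $x_i\in H_{2n-2}(P_i,\Q)$, $1\le i\le r$, be the non-zero components of the relation. Since homology commutes with direct limits, their sum already vanishes in a
finitely generated subgroup containing the $P_i$. We may therefore assume that $\Gamma$ is finitely generated. It then has a subgroup $\Gamma_0$ of finite index which is neat
in the adjoint representation, \cite{Ra}, Theorem~6.11. This group is torsion free. By Lemma~\ref{lem-large}, an element of $\Gamma_0$ fixing a large cusp has a rotational part of finite order.
This part is trivial by neatness, so the large cusps of $\Gamma_0$ are unipotent.

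Now apply the transfer from $\Gamma$ to $\Gamma_0$. The double cosets $\Gamma_0\gamma P_i$ index the $\Gamma_0$-orbits of cusps in the $i$-th $\Gamma$-orbit.
By the double coset formula, the transfers of the classes $\gamma_*x_i$ from $\gamma P_i\gamma^{-1}$ to $\Gamma_0\cap\gamma P_i\gamma^{-1}$ have sum zero in
$H_{2n-2}(\Gamma_0,\Q)$. Each is non-zero, since the transfer is injective on rational homology.
\end{proof}

\section{Limiting examples}\label{sec3}

The examples in this section are not used in the proofs. They indicate where the two main ingredients, the spectral gap and the K\"ahler condition, must enter.

{\bf Example 1.} Let $E=\C/\Z[e^{2\pi i/3}]$. The complement of a certain union of four elliptic curves through the origin in $E\times E$ is a ball quotient of finite volume,
with one cusp of rank $3$ for each curve, \cite{Hi}, \cite{Ho}. A class in $H^1(E\times E,\Z)$ which is non-zero on one of the curves is non-zero on the corresponding cusp.
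The boundary of its Poincar\'e--Lefschetz dual is a relation. So the condition $\delta(\Gamma)<2n$ cannot be dropped from Theorem~\ref{theo2}.

{\bf Example 2.} A non-uniform lattice in $\SO_0(3,1)$, viewed in $\SO_0(4,1)$, has critical exponent $2$, whereas the maximum is $3$. Its cusps satisfy (\ref{tori}).
So the analogue of Theorem~\ref{theo2} for real hyperbolic $4$-space is false.

A connected abelian subgroup of $N$ has dimension at most $n$. Hence a non-uniform lattice in $\SO_0(m,1)$, which contains $\Z^{m-1}$, is not isomorphic to a discrete subgroup of $\PU(n,1)$
when $m\ge n+2$. It is such a subgroup when $m\le n$. Theorem~\ref{theo1} decides the remaining case $m=n+1$ for $n=2$, and we do not know the answer for larger $n$.

{\bf Problem.} For $n\ge3$, can a non-uniform lattice in $\SO_0(n+1,1)$ be isomorphic to a discrete subgroup of $\PU(n,1)$?

\section{Some duality}\label{sec4}

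In this section, $\Gamma$ is torsion free, $M=\Gamma\back X$, and we are given a relation whose non-zero components $x_i\in H_{2n-2}(P_i,\Q)$, $1\le i\le r$, belong to large unipotent cusps.
After multiplying by a positive integer, we may take the $x_i$ to be integral classes with sum zero in $H_{2n-2}(M,\Z)$. Let $C_i=P_i\back B_i$ be as in Lemma~\ref{lem-horoball}.

\subsection{A single cusp}
We drop the index $i$ for the moment. The boundary $\partial C\simeq P\back N$ is an oriented manifold of dimension $2n-1$, and $x$ is dual to a non-zero class in $H^1_c(\partial C,\Z)$.
Classes in this group are represented by maps to $\R/\Z$ which vanish outside a compact set. We choose a representative of the form
\begin{equation}\label{model}
\ph\circ y\ \bmod\Z,
\end{equation}
where $y:N\to\R$ is a non-zero homomorphism and $\ph:\R\to\R$ is smooth, as follows.

(a) If the rank is $2n-1$, then $\partial C$ is compact and the class is a non-zero homomorphism $P\to\Z$. Let $y$ be its extension to $N$, and let $\ph$ be the identity.

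(b) If the rank is $2n-2$, write $A=\ker y$. Then $\partial C\simeq (P\back A)\times\R$, with $y$ as the second coordinate, and $H^1_c(\partial C,\Z)\simeq\Z$.
Replacing $y$ by $-y$ if necessary, the class is represented by (\ref{model}), where $\ph=0$ on $(-\infty,0]$ and $\ph=k$ on $[1,\infty)$, for an integer $k\ge1$.

We regard (\ref{model}) as a map on all of $C$.

\begin{lem}\label{lem-model}
In both cases:\\
{\rm(i)} $\ph\le0$ on $(-\infty,0]$ and $\ph\ge1$ on $[1,\infty)$.\\
{\rm(ii)} The subgroup of $P$ preserving the real valued function $\ph\circ y$ is $P\cap\ker y$, and it is a cocompact lattice in $\ker y$.\\
{\rm(iii)} The form $d(\ph\circ y)$ is square integrable on $C$.
\end{lem}

\begin{proof}
Part (i) is clear, and so is (ii) in case (b). In case (a), the quotient of $\ker y$ by $P\cap\ker y$ is a fiber of the map $P\back N\to\R/y(P)$ and hence is compact.
For (iii), note that $\ph'\circ y$ has compact support on $P\back N$. If $B=\{t\ge t_0\}$, then, by (\ref{volume}) and (\ref{dy}),
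$$\int_C|d(\ph\circ y)|^2\,d\!\vol=\text{const}\cdot\int_{t_0}^\infty e^{(2-2n)t}\,dt,$$
which is finite because $n\ge2$.
\end{proof}

\subsection{Extension to $M$}

\begin{prop}\label{prop-theta}
There is a smooth map $\theta:M\to\R/\Z$ which is given by $\ph_i\circ y_i\bmod\Z$ on each $C_i$ and for which $d\theta$ is square integrable.
\end{prop}

\begin{proof}
Let $M_0$ be the complement of the interiors of the $C_i$. It is an oriented manifold with boundary $\bigsqcup_i\partial C_i$, not compact in general.
Since $C_i\simeq\partial C_i\times[0,\infty)$, the inclusion of $M_0$ in $M$ is a homotopy equivalence. Thus $(x_i)\in H_{2n-2}(\partial M_0,\Z)$ is the boundary of a class in
$H_{2n-1}(M_0,\partial M_0,\Z)$. Under Poincar\'e--Lefschetz duality, this boundary map becomes, up to sign, the restriction
$$H^1_c(M_0,\Z)\longrightarrow H^1_c(\partial M_0,\Z).$$
So there is a map $M_0\to\R/\Z$ of compact support whose restriction to $\partial M_0$ is homotopic, with compact support, to the one given by the maps (\ref{model}).
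Inserting the homotopy in a collar and smoothing, we may assume that it is smooth and is given by the formulas (\ref{model}) near $\partial M_0$.
Extend it over the $C_i$ by the same formulas. Then $d\theta$ has compact support on $M_0$ and is square integrable on each $C_i$, by Lemma~\ref{lem-model} (iii).
\end{proof}

\section{The covering trick}\label{sec5}

The map $\theta$ need not lift to $\R$, and a cusp of rank $2n-1$ has finite volume. Passing to a single cover removes both defects and preserves the spectral gap.
We can then apply the following result, whose proof is the subject of the next section.

\begin{prop}\label{prop-step}
Let $\Gamma'$ be discrete and torsion free, with $\lambda_0(\Gamma')>0$, and let $M'=\Gamma'\back X$. Suppose that the stabilizer $P'$ of $\infty$ in $\Gamma'$ is a cocompact lattice in $\ker y$,
for some non-zero $y$, and that $B$ is a horoball at $\infty$ for which $P'\back B$ embeds in $M'$. Let $G:\R\to\R$ be a smooth function with $G=0$ on $(-\infty,0]$ and $G=1$ on $[1,\infty)$.
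Then there is no smooth function $g$ on $M'$ such that $dg$ is square integrable and $g=G\circ y$ on $P'\back B$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo2}]
Suppose that $\delta(\Gamma)<2n$ and that there is a relation. By Lemma~\ref{lem-reduction}, we may assume that we are in the situation of Section~\ref{sec4}.
Use the coordinates at the first cusp. Lift the map $\theta$ of Proposition~\ref{prop-theta} to a function $f:X\to\R$, normalized so that $f=\ph_1\circ y_1$ on $B_1$.
There is a homomorphism $\chi:\Gamma\to\Z$, possibly zero, with
$$f(\gamma x)=f(x)+\chi(\gamma).$$
Let $\Gamma'=\ker\chi$, so that $f$ is defined on $M'=\Gamma'\back X$. Since $\delta(\Gamma')\le\delta(\Gamma)$, we have $\lambda_0(\Gamma')>0$, by (\ref{corlette}).
By Lemma~\ref{lem-model} (ii), $P'=P_1\cap\Gamma'$ is a cocompact lattice in $\ker y_1$, and $P'\back B_1$ embeds in $M'$.

Choose a smooth function $\psi$ with $\psi=0$ on $(-\infty,0]$ and $\psi=1$ on $[1,\infty)$, and let $g=\psi\circ f$. The form $dg$ vanishes outside the subset $\{0<f<1\}$ of $M'$.
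This subset injects into $M$, because $\chi$ takes integer values. Hence
$$\int_{M'}|dg|^2\ \le\ \sup|\psi'|^2\int_M|d\theta|^2\ <\ \infty.$$
On $P'\back B_1$ we have $g=G\circ y_1$, where $G=\psi\circ\ph_1$. By Lemma~\ref{lem-model} (i), this contradicts Proposition~\ref{prop-step}.
\end{proof}

\section{Constant terms of pluriharmonic functions}\label{sec6}

We keep the notation of Proposition~\ref{prop-step} and write $A=\ker y$. For a smooth $P'$-invariant function $F$ on the interior of $B$, define its constant term by
$$F_A(x)=\int_{P'\back A}F(ax)\,da,$$
where $da$ is the invariant probability measure. This function is $A$-invariant and so depends only on $y$ and $t$. By (\ref{volume}) and the Cauchy--Schwarz inequality,
there is a constant $c>0$ such that
\begin{equation}\label{contraction}
\int_{t_0}^\infty\!\!\int_{\R}|F_A(y,t)|^2\,dy\ e^{-2nt}\,dt\ \le\ c\int_{P'\back B}|F|^2\,d\!\vol,
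\end{equation}
where $B=\{t\ge t_0\}$.

\begin{lem}\label{lem-poly}
If $F$ is real valued and pluriharmonic, then, for each $t$, $F_A(y,t)$ is a polynomial in $y$.
\end{lem}

\begin{proof}
Since $A$ acts holomorphically, $F_A$ is pluriharmonic. After a unitary change of the variable $z$ and a rescaling of $y$, we may assume that $y=\Im z_1$.
For fixed $z$, the function $F_A$ is harmonic in $w$ and independent of the real part of $w$. Hence
$$F_A(z,w)=p(y)+q(y)\,(\Im w-|z|^2)$$
for smooth real functions $p$ and $q$. The derivative $\partial F_A/\partial w=q(y)/2i$ is holomorphic and purely imaginary, so $q$ is constant.
It follows that $p(\Im z_1)-q|z|^2$ is pluriharmonic. Applying the Laplacian in the variable $z_1$, we find that $p''=4q$.
\end{proof}

The next lemma is standard, compare \cite{Gr} and \cite{Li}. The important point is that $u$ itself is square integrable.

\begin{lem}\label{lem-hodge}
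Let $g$ be a smooth real function on $M'$ with $dg\in L^2$. Then $g=h+u$, where $h$ is pluriharmonic and $u\in L^2(M')$.
\end{lem}

\begin{proof}
Let $W$ be the closure of $C_c^\infty(M')$ in the Sobolev space $W^{1,2}(M')$. For $v\in W$ we have $\|dv\|_2^2\ge\lambda_0(\Gamma')\,\|v\|_2^2$.
Hence $dW$ is a closed subspace of the square integrable $1$-forms. Let $du$, with $u\in W$, be the orthogonal projection of $dg$ to this subspace, and let $h=g-u$.
Then $h$ is weakly harmonic, hence smooth, and $dh$ is a square integrable harmonic form. On a K\"ahler manifold the Laplacian preserves types, so $\partial h$ is also a square integrable
harmonic form. Since $M'$ is complete, such a form is closed, \cite{AV}. Thus $\bar\partial\partial h=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-step}]
Suppose that $g$ exists, and write $g=h+u$ as in Lemma~\ref{lem-hodge}. On $B$, the function $g=G\circ y$ is its own constant term, so that
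$$u_A(y,t)=G(y)-h_A(y,t).$$
Since $P'\back B$ embeds in $M'$, the function $u$ is square integrable on $P'\back B$. By (\ref{contraction}), there is a $t$ for which $u_A(\cdot,t)\in L^2(\R)$.
By Lemma~\ref{lem-poly}, $h_A(\cdot,t)$ is a polynomial. Square integrability on $(-\infty,0]$ forces this polynomial to be $0$, while square integrability on $[1,\infty)$ forces it to be $1$.
This is a contradiction.
\end{proof}

\section{What Gauss--Bonnet says about the critical exponent}\label{sec7}

In this section, we prove Theorem~\ref{theo3}. A group of type $\FP_n(\Q)$ is finitely generated. By Selberg's lemma, we may therefore assume that $\Gamma$ is torsion free, and we put $M=\Gamma\back X$.
Restricting a free resolution to subgroups, we obtain a constant $\beta$ such that the rational Betti numbers satisfy
\begin{equation}\label{betti}
\sum_{j=0}^n b_j(\Gamma_1)\le\beta\,|\Gamma:\Gamma_1|
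\end{equation}
for every subgroup $\Gamma_1$ of finite index. The letters $c$ and $C$ now denote positive constants which depend only on $n$ and may change from line to line.
For a compact set $K$, let $K^+$ be its closed $1$-neighborhood.

\subsection{A coarse isoperimetric inequality}
We use the chopping theorem of Cheeger and Gromov, \cite{CG}, Theorem~0.1, in the following form. If $K$ is a compact subset of a complete manifold of dimension $2n$ with
sectional curvatures bounded in absolute value by $4$, there is a compact smooth domain $V$ with
\begin{equation}\label{chop}
K\subset V\subset K^+,\qquad \vol(\partial V)\le C\vol(K^+\setminus K),\qquad |{\rm II}_{\partial V}|\le C.
\end{equation}

\begin{prop}\label{prop-coarse}
For every compact $K\subset M$,
$$\vol(K)\le C\,\big(\vol(K^+\setminus K)+\beta\big).$$
\end{prop}

\begin{proof}
A finitely generated linear group is residually finite. So there is a finite cover $M_1\to M$, of degree $d$, whose injectivity radius is at least $1$ at every point within distance $2$ of the
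preimage $K_1$ of $K$. Let $V\subset M_1$ be given by (\ref{chop}) for $K_1$.

The hypersurface $\partial V$ has bounded curvature, by the Gauss equation. Its geodesics have bounded geodesic curvature in $M_1$ and hence cannot form loops of length less than $c$.
Thus its injectivity radius is at least $c$. It therefore has a good cover of multiplicity at most $C$ by at most $C\vol(\partial V)$ balls of a fixed radius, and its total Betti number satisfies
$$b(\partial V)\le C\vol(\partial V).$$
The Mayer--Vietoris sequence for $V$ and the closure of its complement gives
$$b_j(V)\le b_j(M_1)+b_j(\partial V),$$
while duality gives
$$b_{2n-j}(V)=b_j(V,\partial V)\le b_j(V)+b_{j-1}(\partial V).$$
Using these for $j\le n$, together with (\ref{betti}), we obtain
$$|\chi(V)|\le 2\beta d+C\vol(\partial V).$$
On the other hand, the Euler form of $X$ is a non-zero constant multiple $\kappa$ of the volume form, and the boundary term in the Chern--Gauss--Bonnet formula is a polynomial in the curvature and
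the second fundamental form. Hence
$$|\chi(V)-\kappa\vol(V)|\le C\vol(\partial V).$$
Combining these estimates with (\ref{chop}),
$$d\vol(K)\le\vol(V)\le C\,\big(\,d\vol(K^+\setminus K)+\beta d\,\big),$$
and we divide by $d$.
\end{proof}

\subsection{Sets of finite perimeter}
Let $U\subset M$ be a relatively compact set of finite perimeter $\per(U)$. We round off $U$ by an averaging procedure in the manner of Buser \cite{Bu}.
The averages are taken in $X$, so that the injectivity radius of $M$ plays no role.

\begin{lem}\label{lem-perimeter}
{\rm(i)} $\vol(U)\le C\,(\per(U)+\beta)$.\\
{\rm(ii)} There is a constant $v_0>0$, depending only on $n$, such that $\vol(U)\le C\per(U)$ whenever $\vol(U)\le v_0$.
\end{lem}

\begin{proof}
Let $\tilde U$ be the preimage of $U$ in $X$. For $x\in M$, with lift $\tilde x$, let $m(x)$ be the proportion of the ball $B(\tilde x,1)$ which lies in $\tilde U$, and let $\sigma(x)$ be
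the perimeter of $\tilde U$ inside $B(\tilde x,2)$. The set $K=\{m\ge\frac12\}$ is compact. By unfolding,
\begin{equation}\label{unfold}
\int_M\sigma\,d\!\vol=\vol(B(\tilde x,2))\cdot\per(U).
\end{equation}
The geodesic flow preserves the Liouville measure. Hence, for $F\in C_c^\infty(M)$, the averages of $F$ over spheres of radius $s$ in $X$ differ from $F$ by at most $s\,\|dF\|_1$ in $L^1(M)$.
Approximating the characteristic function $1_U$, we find that $\|m-1_U\|_1\le\per(U)$, and therefore
\begin{equation}\label{UK}
\vol(U)\le\vol(K)+2\per(U).
\end{equation}
If $x\in K^+$, then $\tilde U$ meets $B(\tilde x,2)$ in a set of volume at least $c$. If in addition $x\notin K$, the same holds for the complement of $\tilde U$, and the relative isoperimetric
inequality in $B(\tilde x,2)$ gives $\sigma(x)\ge c$. By (\ref{unfold}),
\begin{equation}\label{shell}
\vol(K^+\setminus K)\le C\per(U).
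\end{equation}
Now (i) follows from (\ref{UK}), (\ref{shell}) and Proposition~\ref{prop-coarse}.

For (ii), consider the thick-thin decomposition of $M$ for a Margulis constant. If $x$ is in the thick part, the projection $B(\tilde x,2)\to M$ has multiplicity at most $C$.
If such an $x$ lies in $K^+$, it follows that $\vol(U)\ge c$. Thus, for a suitable $v_0$, the condition $\vol(U)\le v_0$ implies that $K^+$ lies in the thin part.

Each component of the thin part is isometric to an open subset of $Q\back X$, where $Q$ is parabolic or is generated by a loxodromic element, \cite{BGS}. On $Q\back X$ there is a
$1$-Lipschitz function $\ell$ with $\operatorname{div}\nabla\ell\ge1$ in the sense of distributions. Indeed, we may take $-t$ in the first case and the distance to the axis in the second.
Integration by parts then gives $\|F\|_1\le\|dF\|_1$ for every non-negative Lipschitz function $F$ with compact support in the thin part. Taking $F=\max(0,1-d(\cdot,K))$, we get
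$\vol(K)\le\vol(K^+\setminus K)$. Now (ii) follows from (\ref{UK}) and (\ref{shell}).
\end{proof}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem~\ref{theo3}]
Suppose that $\delta(\Gamma)=2n$. By (\ref{corlette}) and Cheeger's inequality, there are compact smooth domains $U_j\subset M$ with $\per(U_j)/\vol(U_j)\to0$.
By Lemma~\ref{lem-perimeter} (i), their volumes are bounded, so that $\per(U_j)\to0$. By part (ii), $\vol(U_j)>v_0$ for large $j$.

Pass to a subsequence with $\sum_j\per(U_j)\le1$. Every finite union of the $U_j$ then has perimeter at most $1$. By Lemma~\ref{lem-perimeter} (i) again, the union of all the $U_j$ has finite volume.
By the local compactness of functions of bounded variation, a further subsequence of the functions $1_{U_j}$ converges almost everywhere, and hence in $L^1(M)$ by dominated convergence.
The limit has variation zero and so is constant. It is integrable, with integral at least $v_0$. Thus $M$ has finite volume, and $\Gamma$ is a lattice.
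\end{proof}

\section{Groups of $3$-manifolds}\label{sec8}

We now take $n=2$. Recall that a discrete subgroup of $\PU(2,1)$ with an infinite cyclic normal subgroup is elementary, and hence virtually nilpotent, and that a discrete subgroup isomorphic to $\Z^2$ is parabolic.

\begin{proof}[Proof of Theorem~\ref{theo1}]
Suppose that $\Gamma\simeq\pi_1(Y)$ is discrete in $\PU(2,1)$. Assume first that the interior of $Y$ is hyperbolic of finite volume. The group $\Gamma$ is finitely presented and has cohomological dimension $2$.
A torsion free lattice in $\PU(2,1)$ is cocompact or has a cusp of rank $3$, and so has cohomological dimension at least $3$. Thus $\Gamma$ is not a lattice, and $\delta(\Gamma)<4$ by Theorem~\ref{theo3}.

The subgroups $\pi_1(T_i)$ are pairwise non-conjugate maximal virtually nilpotent subgroups of $\Gamma$. Each fixes a cusp, and the stabilizer of a cusp is virtually nilpotent.
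Hence they are the full stabilizers of inequivalent cusps. Since $Y$ is aspherical, (\ref{tori}) is a relation, contrary to Theorem~\ref{theo2}.
This also proves the assertion about non-uniform lattices in $\PSL_2(\C)$, each of which has a torsion free subgroup of finite index.

Now let $Y$ be any irreducible manifold as in the theorem. If its boundary is compressible, it is a solid torus. Otherwise, cut $Y$ along incompressible tori into Seifert fibered pieces and hyperbolic
pieces of finite volume, cf.\ \cite{AFW}, Chapter~1. Every piece has non-empty incompressible boundary, and its group is a subgroup of $\Gamma$. By the first case, there are no hyperbolic pieces.
The group of a Seifert piece has an infinite cyclic normal subgroup and so is virtually nilpotent. The piece is then $T^2\times[0,1]$ or the twisted interval bundle over the Klein bottle.
A connected manifold with non-empty boundary assembled from such pieces is again one of these two. The exterior of a non-trivial knot is irreducible and is none of the three manifolds listed, as one sees
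from its first homology group.

Conversely, the maps
$$\gamma_1(z,w)=(z+1,\,w+2iz+i),\qquad \gamma_2(z,w)=(-z,\,w+1)$$
satisfy $\gamma_2\gamma_1\gamma_2^{-1}=\gamma_1^{-1}$, and $\gamma_1$ and $\gamma_2^2$ generate a discrete copy of $\Z^2$ in $N$. So $\gamma_1$ and $\gamma_2$ generate a discrete Klein bottle group,
which contains the other two groups in question.
\end{proof}

We end with three further consequences. The first is a linear bound for the number of cusps.

\begin{cor}
Let $\Gamma$ be a finitely presented discrete subgroup of $\PU(2,1)$ which is not a lattice, and let $c_k$ be the number of $\Gamma$-orbits of unipotent cusps of rank $k$. Then
$$c_2+2c_3\le b_2(\Gamma).$$
\end{cor}

\begin{proof}
The second Betti number is $1$ for a $2$-torus and $2$ for a compact quotient of the $3$-dimensional Heisenberg group by a lattice. Apply Theorems~\ref{theo2} and~\ref{theo3}.
\end{proof}

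The second concerns representations which are faithful only on the boundary. It applies, for example, to knot exteriors.

\begin{cor}
Suppose that $\partial Y$ is a single torus $T$ and that the image $\Gamma$ of a representation {\rm(\ref{rho})} is discrete. Suppose that $\pi_1(T)\to\Gamma$ is injective and that the cusp fixed by its image
is unipotent. Then $\delta(\Gamma)=4$. In particular, $\Gamma$ is either a lattice or is not finitely presented.
\end{cor}

\begin{proof}
Let $P\subset N$ be the stabilizer of the cusp. If the rank is $2$, the image of $\pi_1(T)$ has finite index in $P$. If the rank is $3$, this image is a lattice in a subgroup $\ker y$,
and so has finite index in the fundamental group of a fiber of a fibration of $P\back N$ over the circle. In either case, $[T]$ has non-zero image in $H_2(P,\Q)$.
Its image in $H_2(\Gamma,\Q)$ vanishes, since $T$ bounds $Y$. Now apply Theorems~\ref{theo2} and~\ref{theo3}.
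\end{proof}

The third says that the fibers of cusped hyperbolic mapping tori have no counterpart in the complex hyperbolic plane.

\begin{cor}
Let $S$ be an oriented surface of finite type with at least one puncture, and let $\phi$ be an automorphism of $\pi_1(S)$ induced by an orientation preserving pseudo-Anosov map.
If $\rho:\pi_1(S)\to\PU(2,1)$ is discrete and faithful, then $\rho\circ\phi$ is not conjugate to $\rho$.
\end{cor}

\begin{proof}
Otherwise $\rho$ extends to $\Pi=\pi_1(S)\rtimes_\phi\Z$. By Thurston's hyperbolization theorem, cf.\ \cite{AFW}, Chapter~1, $\Pi$ is a non-uniform lattice in $\PSL_2(\C)$.
In particular, the centralizer of $\pi_1(S)$ in $\Pi$ is trivial. The kernel of the extension meets $\pi_1(S)$ trivially and hence centralizes it, so the extension is faithful.

Suppose that $\rho(\gamma_j)\to1$ for a sequence $\gamma_j\in\Pi$. For each of the finitely many generators $\alpha$ of $\pi_1(S)$, the elements $\rho([\gamma_j,\alpha])$ lie in the discrete group
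$\rho(\pi_1(S))$ and tend to $1$. Hence, for large $j$, $\gamma_j$ centralizes $\pi_1(S)$ and is trivial. So the extension is also discrete, contrary to Theorem~\ref{theo1}.
\end{proof}

\end{document}
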